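# Tukey's median and the deepest fit in the multivariate linear model are fully efficient in high dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Estimates of maximum depth for the multivariate linear model, of which Tukey's median is the simplest, are affine equivariant, have no tuning constant, and have a contamination bias that does not grow with the dimension. They are usually regarded as inefficient. We prove that the inefficiency disappears in high dimension. With $p$ normal predictors, $q$ responses and normal errors, if $p,q\to\infty$ and $pq/n\to0$, the deepest fit is asymptotically equivalent to least squares. Likewise, Tukey's median and the projection median are equivalent to the sample mean. The equivalence survives the arbitrary replacement of $o(\sqrt{npq})$ observations, and this order is optimal. We also find the exact efficiency under normal scale mixture errors, and prove asymptotic normality. The proof uses disorder chaos in spin glasses.

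## 1. Introduction

Let $z_i=(y_i',x_i')$, $1\le i\le n$, be i.i.d. observations from the multivariate linear model (MLM)

$$y_i=B_0'x_i+u_i, \tag{1.1}$$

with responses $y_i\in\mathbb R^q$, predictors $x_i\in\mathbb R^p$, and errors $u_i$ independent of the predictors. For $p=1$ and $x_i=1$ this is the location model. The least squares estimate (LSE) is efficient under normal errors, but one outlier can move it arbitrarily far. A central aim of robust statistics is an equivariant estimate that is as precise as the LSE on clean data and has a small bias under contamination.

One family of proposals is based on smooth estimating equations. It includes the MM-estimates of Yohai [30], which Kudraszow and Maronna [17] extended to the MLM. These combine a breakdown point near $1/2$ with a prescribed efficiency. However, a high breakdown point only says that the bias is finite. He and Simpson [16] showed that the contamination sensitivity of locally linear estimates grows at least like the square root of the dimension. Rocke [24] observed that S-estimates lose their ability to reject outliers as the dimension grows.

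A second family examines all one-dimensional projections of the data. It includes Tukey's median [27, 13], the deepest regression of Rousseeuw and Hubert [25], their common extension to the MLM [23, 14], and the projection estimates of Maronna and Yohai [19] and Tyler [28]. Their bias is bounded independently of the dimension [1, 10, 19].

Much less is known about the precision of this second family. In fixed dimension the limit laws are described only implicitly, as minimizers of suprema of Gaussian processes [2, 21, 32]. The efficiency of Tukey's median is $2/\pi$ for $q=1$, and otherwise has been assessed by simulation. In growing dimension, Chen, Gao and Ren [9] and Gao [14] obtained the optimal rate up to a constant factor; see also [22]. Full efficiency has been sought through other estimates, designed to behave like the LSE on clean data [15, 20, 12, 18].

In this paper we determine the first-order behavior of the depth and projection estimates in high dimension. Tukey's median, the projection median, and the deepest fit with many predictors and responses turn out to be fully efficient without any modification. The only requirement on the sample size is $pq/n\to0$, which the LSE itself needs for consistency.

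Section 2 gives the definitions and assumptions, and Section 3 deals with bias and breakdown. Section 4 contains the main theorem. Asymptotic normality is treated in Section 5 and projection estimates in Section 6. Section 7 lists what remains open. The proofs are collected in the Appendix.

## 2. Definition and properties

**Definition 1** ([23, 14]). The *depth* of $B\in\mathbb R^{p\times q}$ in the sample $Z=\{z_1,\dots,z_n\}$ is

$$\operatorname{depth}(B,Z)=\min_{U\in\mathbb R^{p\times q},\,U\ne0}\ \frac1n\,\#\{i:\ x_i'U(y_i-B'x_i)\le0\}.$$

A *deepest fit* $\widehat B(Z)$ is any maximizer of the depth.

In the location model this is Tukey's median, and for $q=1$ it is the deepest regression. The set of deepest fits is equivariant under $y\mapsto y+B'x$ and under nonsingular linear transformations of $x$ and of $y$. No preliminary scale or scatter estimate is involved.

The dimensions and parameters may depend on $n$. Put $m=pq$. We assume the following throughout.

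**(A1)** The predictor $x$ is either centered normal, or has first coordinate $1$ (an intercept) and the other coordinates jointly normal. The matrix $E(xx')$ is nonsingular.

**(A2)** $u=\zeta\,\Sigma_0^{1/2}e$, where $\Sigma_0$ is positive definite, $e\sim N_q(0,I)$, and $\zeta>0$ has a fixed distribution with $E\zeta^{-1}<\infty$. The variables $x,e,\zeta$ are independent.

**(A3)** $m/n\to0$, and one of the following holds:

- **(L)** $x=1$ and $q\to\infty$ (location);
- **(M)** $p\to\infty$ and $q\to\infty$ (multivariate regression);
- **(R)** $q=1$, $p\to\infty$, and there is no intercept (univariate regression).

Assumption (A2) covers the normal distribution ($\zeta=1$) and all multivariate $t$ distributions, including the Cauchy. We measure errors in the invariant norm

$$\|B\|^2=\operatorname{tr}\big(\Sigma_0^{-1}B'E(xx')B\big).$$

Let $\mathcal Z_\nu$ be the set of samples obtained from $Z$ by replacing at most $\nu$ observations with arbitrary values. A statement holds *uniformly on* $\mathcal Z_\nu$ if it holds uniformly over all $Z^*\in\mathcal Z_\nu$ and all choices of the estimate at $Z^*$. Thus the outliers may depend on the whole sample.

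## 3. Bias and breakdown point

The following bound is essentially known [9, 14, 31]. We include its short proof because the main theorem uses it.

**Theorem 1.** *For each $\varepsilon_0<1/4$ there is a constant $K$, depending only on $\varepsilon_0$ and the law of $\zeta$, with the following property. With probability tending to one, for all $\nu\le\varepsilon_0n$ and uniformly on $\mathcal Z_\nu$,*

$$\|\widehat B(Z^*)-B_0\|\le K\big(\nu/n+\sqrt{m/n}\big).$$

A simple safeguard raises the breakdown point to that of an MM-estimate. Let $\operatorname{sc}(B,v)$ be the $([n/2]+1)$th smallest of the numbers $|v'(y_i-B'x_i)|$.

**Definition 2.** The *safeguarded deepest fit* $\widehat B^+$ equals $\widehat B$ if

$$\operatorname{sc}(\widehat B,v)\le2\inf_B\operatorname{sc}(B,v)\quad\text{for all }v\in\mathbb R^q. \tag{3.1}$$

Otherwise it equals the MM-estimate $\widehat B_{MM}$ of [17].

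Write $\varepsilon^*$ for the finite sample replacement breakdown point. Let $k_n$ be the largest number of $z_i$ in a hyperplane through the origin, and suppose $k_n<n/2$.

**Proposition 2.** *(a) $\varepsilon^*(Z,\widehat B^+)\ge\min\{\varepsilon^*(Z,\widehat B_{MM}),\,([n/2]-k_n)/n\}$.*

*(b) If $\nu_n=o(n)$, then with probability tending to one $\widehat B^+=\widehat B$ on all of $\mathcal Z_{\nu_n}$.*

Hence the asymptotic results below also hold for $\widehat B^+$.

## 4. Asymptotic efficiency

In cases (L) and (M) put $\kappa=E\zeta^{-1}$ and $v_i=u_i/\zeta_i$. In case (R) put $\kappa=\sqrt{2/\pi}\,E\zeta^{-1}$ and $v_i=\Sigma_0^{1/2}\operatorname{sgn}(u_i)$. Define, from the uncontaminated sample, the linear statistic

$$\widetilde B_n=B_0+\frac1{\kappa n}E(xx')^{-1}\sum_{i=1}^nx_iv_i'.$$

The following is our main result.

**Theorem 3.** *Assume (A1)–(A3), and let $\nu_n=o(\sqrt{nm})$. Then, uniformly on $\mathcal Z_{\nu_n}$,*

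$$\|\widehat B(Z^*)-\widetilde B_n\|=o_P\big(\sqrt{m/n}\big)\qquad\text{and}\qquad\frac nm\,\|\widehat B(Z^*)-B_0\|^2\xrightarrow{P}\frac1{\kappa^2}.$$

Let $\widehat B_{LS}$ be the LSE computed from the uncontaminated sample.

**Corollary 4.** *If in addition $E\zeta^2<\infty$, then uniformly on $\mathcal Z_{\nu_n}$,*

$$\frac{\|\widehat B_{LS}-B_0\|^2}{\|\widehat B(Z^*)-B_0\|^2}\xrightarrow{P}\kappa^2E\zeta^2.$$

*In cases (L) and (M) this limit is at least $1$. For normal errors in these cases it equals $1$, and*

$$\|\widehat B(Z^*)-\widehat B_{LS}\|=o_P\big(\|\widehat B_{LS}-B_0\|\big).$$

So in high dimension Tukey's median loses nothing to the sample mean at the normal model, and it is better at every other normal scale mixture covered by the corollary. In case (R) the normal efficiency is $2/\pi$, that of least absolute deviations.

No estimate keeps this equivalence with a larger order of outliers.

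**Proposition 5.** *Let the errors be normal and $\nu_n\ge\gamma\sqrt{nm}$ with $\gamma>0$. For any estimates $T_n$ there are values of $B_0$ for which, with probability at least $1/2-o(1)$,*

$$\sup_{Z^*\in\mathcal Z_{\nu_n}}\|T_n(Z^*)-\widehat B_{LS}\|\ge\frac\gamma3\sqrt{m/n}.$$

**Remark 1.** The idea of the proof is easiest to see for Tukey's median. Maximizing the depth amounts to minimizing $\sup_{|U|=1}\{R(U)+\langle U,h\rangle\}$, where $h$ is proportional to $\widetilde B_n-B$. The process $R$ has covariance $(2/\pi)(\arcsin t-t)$, with $t=\langle U,V\rangle$. Its supremum has the same order as the rescaled sampling error, so it cannot be treated as a remainder.

However, this covariance has no linear term. It is that of a spherical spin glass without external field, and such a process has many nearly orthogonal near-maximizers. No choice of $h$ lowers all of them, while tilting them slightly towards $h$ raises the supremum. The minimum is therefore near $h=0$.

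## 5. Asymptotic normality

In high dimension the implicit limit laws of [2, 21] give way to normal ones.

**Theorem 6.** *Assume (A1)–(A3), and let $\widehat B$ be an equivariant choice of deepest fit. Let $K_n\ne0$ be nonrandom $p\times q$ matrices. In case (M) with intercept, suppose that the first row of $K_n$ is zero. Then*

$$\frac{\kappa\sqrt n\ \operatorname{tr}\big(K_n'(\widehat B(Z)-B_0)\big)}{\operatorname{tr}\big(\Sigma_0K_n'E(xx')^{-1}K_n\big)^{1/2}}\xrightarrow{d}N(0,1).$$

For normal data, for example, each coordinate of Tukey's median has the same limit law as that coordinate of the sample mean.

## 6. Projection estimates

In case (L), the *projection median* [28, 32] minimizes over $\mu$ the outlyingness

$$\sup_{v\ne0}\frac{|\operatorname{med}_i(v'y_i)-v'\mu|}{\operatorname{MAD}_i(v'y_i)}.$$

In case (R), the *projection estimate* of Maronna and Yohai [19] minimizes over $B$

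$$\sup_{v\ne0}\ \Big|\operatorname{med}_i\frac{y_i-B'x_i}{v'x_i}\Big|\ \operatorname{med}_i|v'x_i|,$$

where ratios with $v'x_i=0$ are omitted. Both have asymptotic breakdown point $1/2$ without any safeguard.

**Theorem 7.** *Theorem 3, Corollary 4 and Theorem 6 hold for the projection median in case (L) and for the projection estimate in case (R).*

## 7. Conclusions

We have shown that a bias independent of the dimension need not cost any efficiency when the dimension is large. The projection median is affine equivariant and has no tuning constant, its asymptotic breakdown point is $1/2$, and its normal efficiency tends to one. The safeguarded deepest fit has the same breakdown point and efficiency in the MLM with many predictors and responses.

The proof gives no useful rate for the convergence of the efficiency. It does not cover nonnormal designs, $n$ proportional to $pq$, or a bounded $p$ or $q$ outside cases (L) and (R). We have not treated the estimation of $\Sigma_0$. Nor have we treated computation, which is hard for many estimates of this kind [3].

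## A. Appendix

We first fix notation. For $p\times q$ matrices, $\langle U,V\rangle=\operatorname{tr}(U'V)$, $|U|$ is the Frobenius norm, $|U|_{op}$ is the spectral norm, and $\mathbb S=\{U:|U|=1\}$. The $L^2$ norm of a random variable is $\|\cdot\|_2$. The letters $c,C$ denote positive absolute constants, and $\varphi,\Phi$ are the standard normal density and distribution function. We put $\operatorname{sgn}t=1$ for $t>0$ and $-1$ otherwise. The empirical measure of the uncontaminated sample is $P_n$, and $\mathbb G_n=\sqrt n(P_n-P)$.

By equivariance we may assume that $B_0=0$, that $\Sigma_0=I$, and that the random coordinates of $x$ are independent standard normal. Then $\|B\|=|B|$ and $y=\zeta e$. Put

$$s=xe'\ \text{ in cases (L) and (M)},\qquad s=\operatorname{sgn}(e)\,x\ \text{ in case (R)},$$

and $S_n=n^{-1/2}\sum_is_i$, so that $\widetilde B_n=S_n/(\kappa\sqrt n)$. In cases (L) and (R), $s$ is standard normal.

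For $U\in\mathbb S$, the variable $|U'x|^2$ is a convex combination of squares of normal variables with second moment one. If it is at most $t^2$, then the squares not exceeding $2t^2$ carry at least half of the weight. Hence

$$P(|U'x|\le t)\le Ct. \tag{A.1}$$

The variable $\langle U,s\rangle$ is symmetric. Conditioning on $x$ and using convexity gives

$$E\langle U,s\rangle^2=1,\qquad E\exp(|\langle U,s\rangle|/2)\le C. \tag{A.2}$$

We use Dudley's bound, Sudakov's minoration, the Sudakov–Fernique inequality and Gaussian concentration [4]. The last says that the supremum $M$ of a centered Gaussian process with variances at most $v^2$ satisfies $Ee^{\theta(M-EM)}\le e^{\theta^2v^2/2}$. We also use Chatterjee's inequality [7]: if the mean squared increments of two centered Gaussian vectors in $\mathbb R^N$ differ by at most $\gamma$, their expected maxima differ by at most $\sqrt{\gamma\log N}$.

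Let

$$\psi_{U,B}(z)=\operatorname{sgn}\big(x'U(y-B'x)\big).$$

These are signs of quadratic polynomials in $2m$ parameters, so they form a class of VC dimension at most $Cm$ [29]. Suppose $\mathcal F$ consists of such functions, or of differences of two of them, with $L^2$ norms at most $v\le2$. The maximal inequality for VC classes [11, Corollary 5.1] gives

$$E\sup_{f\in\mathcal F}|\mathbb G_nf|\le Cv\sqrt{m\log(C/v)}+Cm\log(C/v)/\sqrt n. \tag{A.3}$$

By the bounded differences inequality it follows that, with probability tending to one,

$$\sup_{U,B}|\mathbb G_n\psi_{U,B}|\le C\sqrt m. \tag{A.4}$$

Finally put $M_n(B)=1-2\operatorname{depth}(B,Z)=\sup_{U\ne0}P_n\psi_{U,B}$. Replacing $\nu$ observations changes this function by at most $2\nu/n$. Therefore

$$M_n(\widehat B(Z^*))\le\inf_BM_n(B)+4\nu/n\qquad(Z^*\in\mathcal Z_\nu). \tag{A.5}$$

**Proof of Theorem 1.** We have $E\psi_{U,0}=0$. By (A.1), for $B\ne0$,

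$$E\psi_{-B,B}=E[2\Phi(|B'x|/\zeta)-1]\ge\omega(|B|),\qquad\omega(t)=\int_0^1E[2\Phi(cta/\zeta)-1]\,da.$$

So (A.4) and (A.5) give $\omega(|\widehat B(Z^*)|)\le4\nu/n+C\sqrt{m/n}$. The right side is eventually bounded away from $1$. Since $\omega$ is concave and increases from $0$ to $1$, the result follows. ∎

**Proof of Proposition 2.** (a) Suppose that fewer than $[n/2]-k_n$ observations are replaced and that (3.1) holds. Let $a=\max_i|y_i|$ in the original sample, and let $v$ be a coordinate vector. Then $\operatorname{sc}(0,v)\le a$, so $\operatorname{sc}(\widehat B,v)\le2a$. Thus more than $k_n$ original observations satisfy $|x_i'\widehat Bv|\le3a$. Their predictors span $\mathbb R^p$, and there are finitely many possible subsets. Hence $\widehat Bv$ is bounded in terms of $Z$.

(b) Slabs in $\mathbb R^{p+q}$ have VC dimension $O(m)$. Their frequencies in $Z^*$ therefore converge uniformly to their probabilities. Let $t_0>0$ be the median of $|\zeta e_1|$. Since $\zeta e_1$ is symmetric and unimodal, $\inf_B\operatorname{sc}(B,v)\ge t_0-o_P(1)$ uniformly over unit vectors $v$. Theorem 1 gives $\operatorname{sc}(\widehat B,v)\le t_0+o_P(1)$ uniformly. This implies (3.1). ∎

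The proof of Theorem 3 requires several lemmas. For $U\ne0$ define

$$\sigma_U=\operatorname{sgn}\langle U,s\rangle=\psi_{U,0},\qquad g(U)=E(\sigma_Us),\qquad f_U=\sigma_U-\langle g(U),s\rangle.$$

These depend only on $U/|U|$. The function $f_U$ is the residual of $\sigma_U$ after orthogonal projection on the linear functions of $s$. Put

$$F_n(h)=\sup_{U\ne0}\{\mathbb G_nf_U+\langle g(U),h\rangle\}.$$

Let $Y$ be the centered Gaussian process, linear in $f\in L^2$, with $EY(f)Y(f')=Eff'$. Write

$$Y_U=Y(f_U),\qquad\Gamma=E\sup_UY_U.$$

The first three lemmas reduce the problem to a study of $Y$.

**Lemma 8.** *For fixed $K$, uniformly in $U\ne0$ and $|B|\le K\sqrt{m/n}$,*

$$\sqrt n\,P_n\psi_{U,B}=\mathbb G_nf_U+\langle g(U),S_n-\kappa\sqrt nB\rangle+o_P(\sqrt m).$$

**Proof.** Put $t=|B'x|/\zeta$. Given $x$ and $\zeta$, the probability that $\psi_{U,B}\ne\sigma_U$ is at most $t$. Since $Et\to0$, (A.3) shows that $\mathbb G_n\psi_{U,B}=\mathbb G_n\sigma_U+o_P(\sqrt m)$ uniformly. Also $\mathbb G_n\sigma_U=\mathbb G_nf_U+\langle g(U),S_n\rangle$.

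Shifting $e$ gives

$$E\psi_{U,B}=E\big[\sigma_U\exp(-x'Be/\zeta-t^2/2)\big].$$

Replacing the exponential by $1-x'Be/\zeta$ causes an error of at most

$$CE\min(t,t^2)\le CE\min(|B|/\zeta,|B|^2/\zeta^2)=o(|B|),$$

by dominated convergence. Hence $E\psi_{U,B}=-\kappa\langle g(U),B\rangle+o(|B|)$. In case (R) we used that $x'Be=|e|\langle B,s\rangle$, with $|e|$ independent of $s$. ∎

**Lemma 9.** *For $U,V\in\mathbb S$, each of $\|\sigma_U-\sigma_V\|_2$, $\|f_U-f_V\|_2$ and $|g(U)-g(V)|$ is at most $C|U-V|^{1/4}$. For $0<\delta\le1$,*

$$E\sup_{|U-V|\le\delta}|Y_U-Y_V|\le C\delta^{1/5}\sqrt m.$$

*For fixed $\delta$ and large $n$ the same bound holds for the process $\mathbb G_nf_U$.*

**Proof.** Given $x$, the probability that $\sigma_U\ne\sigma_V$ is the angle between $U'x$ and $V'x$ divided by $\pi$. This is at most $|(U-V)'x|/|U'x|$. By (A.1), $P(\sigma_U\ne\sigma_V)\le Ct+|U-V|/t$ for every $t>0$. Taking $t=|U-V|^{1/2}$ gives the first bound, and the next two follow by orthogonal projection. The remaining claims follow from Dudley's bound, from (A.3), and from $E|S_n|\le\sqrt m$. ∎

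The next lemma uses Lindeberg's replacement method, as in universality proofs for spin glasses [6], applied here to exponential moments.

**Lemma 10.** *Fix $K,v,a>0$. Let $\mathcal F$ be a set of at most $e^{Km}$ convex combinations of the $f_U$, each with $L^2$ norm at most $v$. Then, uniformly over such sets,*

$$P\Big(\big|\max_{\mathcal F}\mathbb G_nf-E\max_{\mathcal F}Y(f)\big|\ge a\sqrt m\Big)\le\exp\Big(-\frac{ma^2}{2v^2}+o(m)\Big).$$

**Proof.** Fix $\theta\ne0$ and $\beta\ge|\theta|$. Put $\lambda=\theta/\beta$, $t=\beta\sqrt{m/n}$, and

$$\Xi=\sum_{f\in\mathcal F}\exp\Big(t\sum_if(s_i)\Big).$$

Then $\Xi^\lambda$ is within a factor $e^{|\lambda|Km}$ of $\exp(\theta\sqrt m\max_{\mathcal F}\mathbb G_nf)$.

Replace the vectors $(f(s_i))_{f\in\mathcal F}$, one at a time, by independent copies of $(Y(f))_{f\in\mathcal F}$. Given the other vectors, $\Xi^\lambda$ is a constant times $[e^{tX}]^\lambda$. Here $X$ is the vector being replaced, and $[\cdot]$ is a weighted average over $\mathcal F$ whose weights do not depend on $X$.

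The function $\chi(t)=E[e^{tX}]^\lambda$ has $\chi(0)=1$ and $\chi'(0)=0$. The value $\chi''(0)$ is bounded and depends only on the covariance of $X$. Since $|\lambda|\le1$,

$$\Big|\frac{d^3}{dt^3}[e^{tX}]^\lambda\Big|\le C[e^{tX}]^{\lambda-1}\big[|X|^3e^{tX}\big]\le C[e^{t|X|}]^2\big[|X|^3e^{t|X|}\big]\le C\big[|X|^3e^{3t|X|}\big].$$

By (A.2), the last expression has bounded expectation for $0\le t\le1/10$. Each replacement therefore multiplies $E\Xi^\lambda$ by $1+O(t^3)$, and $nt^3=o(m)$. Since $\beta$ can be taken arbitrarily large,

$$\log E\exp\big(\theta\sqrt m\max_{\mathcal F}\mathbb G_nf\big)=\log E\exp\big(\theta\sqrt m\max_{\mathcal F}Y(f)\big)+o(m).$$

Now apply Gaussian concentration and Markov's inequality with $\theta=\pm a/v^2$. ∎

In case (M) the process $Y$ is not invariant under all rotations of $\mathbb S$. We compare it with processes that are. Let $G$ be a standard normal $p\times q$ matrix, independent of everything else. For a symmetric real random variable $A$ put $b(A)=2E\varphi(A)$. Let $X_A$ be the centered Gaussian process on $\mathbb S$ with the same covariance as

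$$\operatorname{sgn}(A+\langle H,G\rangle)-b(A)\langle H,G\rangle,\qquad H\in\mathbb S, \tag{A.6}$$

and put $\Gamma(A)=E\sup_HX_A(H)$.

Expand $\operatorname{sgn}(a+z)=\sum_{l\ge0}\alpha_l(a)h_l(z)$ in orthonormal Hermite polynomials. Then $\alpha_0=2\Phi-1$, $\alpha_1=2\varphi$ and $\sum_l\alpha_l^2=1$. The mean squared increment of $X_A$ between two points at angle $\theta$ is

$$d_A(\theta)=4EQ(\theta,A)-2b(A)^2(1-\cos\theta),\qquad Q(\theta,a)=P(|a+N_1|<|N_2|). \tag{A.7}$$

Here $N_1,N_2$ are independent centered normal variables with standard deviations $\cos(\theta/2)$ and $\sin(\theta/2)$. In particular $d_A(\theta)\le C\theta$. So $X_A$ satisfies the oscillation bound of Lemma 9, and $\Gamma(A)\le C\sqrt m$.

Conversely, for each $K$ there is $c_K>0$ such that

$$d_A(\theta)\ge c_K\theta\quad(0\le\theta\le\pi)\qquad\text{whenever }EA^2\le K^2. \tag{A.8}$$

To see this, note that by Jensen's inequality $d_A(\theta)$ is at least the mean, over $a=A$, of

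$$4Q(\theta,a)-2\alpha_1(a)^2(1-\cos\theta)=2\sum_{l\ge2}\alpha_l(a)^2(1-\cos^l\theta).$$

This function is continuous. It is positive for $0<\theta\le\pi$, because the odd part of $z\mapsto\operatorname{sgn}(a+z)$ is not linear. Divided by $\theta$, it tends to $(4/\pi)e^{-a^2/2}$ as $\theta\to0$, uniformly for $|a|\le2K$. Since $P(|A|\le2K)\ge3/4$, (A.8) follows.

In case (M) put $r=[\min(p,q)^{1/2}]$ and $\tau_n=r^{-1/3}$, and define

$$\mathcal H(V_1,\dots,V_k)=\{H\in\mathbb S:\ |H|_{op}\le\tau_n,\ \ |\langle H,V_j\rangle|\le\tau_n\text{ for all }j\}.$$

In cases (L) and (R) put $\tau_n=m^{-1/4}$ and omit the condition on $|H|_{op}$. For fixed $k$ and bounded $|V_j|$, a uniform point of $\mathbb S$ belongs to this set with probability tending to one. Indeed, its spectral norm is $O_P(p^{-1/2}+q^{-1/2})$, and its inner products with the $V_j$ are $O_P(m^{-1/2})$.

**Lemma 11.** *Fix $k$ and a bound on $|V_1|,\dots,|V_k|$, and let $\mathcal H=\mathcal H(V_1,\dots,V_k)$. The following statements hold uniformly.*

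*(a) For $H,\bar H\in\mathcal H$, the joint law of $\langle V_1,s\rangle,\dots,\langle V_k,s\rangle,\langle H,s\rangle,\langle\bar H,s\rangle$ changes by $o(1)$ in Prokhorov distance when the last two variables are replaced by $\langle H,G\rangle,\langle\bar H,G\rangle$.*

*(b) Let $X_1,\dots,X_k$ be jointly Gaussian processes with the joint covariance of the variables (A.6) for $A=\langle V_1,s\rangle,\dots,\langle V_k,s\rangle$. For every nonempty $T\subset\mathcal H^k$,*

$$E\sup_T\frac1k\sum_jY_{V_j+H_j}=E\sup_T\frac1k\sum_jX_j(H_j)+o(\sqrt m).$$

**Proof.** (a) This is immediate when $s$ is normal, so consider case (M). Let $V$ be a linear combination of the $V_j$, and $J$ one of $H$ and $\bar H$, with fixed coefficients. We have

$$Ee^{i\langle V+J,s\rangle}=E\exp\big(-\tfrac12|V'x|^2-\tfrac12x'(2V+J)J'x\big).$$

The last quadratic form has mean $2\langle V,J\rangle+|J|^2=|J|^2+o(1)$. Its variance is at most $C|2V+J|^2|J|_{op}^2=o(1)$. The characteristic function is therefore $e^{-|J|^2/2}Ee^{i\langle V,s\rangle}+o(1)$. All the laws involved are tight, so (a) follows by passing to convergent subsequences.

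(b) Part (a) also lets us replace $\langle H,s\rangle$ and $\langle\bar H,s\rangle$ by normal variables in the expected products of two factors that occur below. The products are uniformly integrable by (A.2). The discontinuities of the signs have probability zero in every limit, since the argument of each sign contains an independent standard normal summand.

Let $V$ be one of the $V_j$, and put $b=b(\langle V,s\rangle)$ and $g_0(V)=E[\alpha_0(\langle V,s\rangle)s]$. Write any $J\in\mathbb S$ as $J=aH+J_1$ with $J_1\perp H$. Applying (a) with the pair $V,J_1$ gives

$$\langle g(V+H),J\rangle=ab+\langle g_0(V),J_1\rangle+o(1),\qquad\langle g_0(V),H\rangle=o(1).$$

Hence $|g(V+H)-g_0(V)-bH|=o(1)$. Thus $f_{V+H}+\langle g_0(V),s\rangle$ is within $o(1)$ in $L^2$ of $\sigma_{V+H}-b\langle H,s\rangle$.

By (a) again, the covariances of the processes $Y_{V_j+H}+Y(\langle g_0(V_j),s\rangle)$ differ by $o(1)$ from those of the $X_j(H)$. The added terms are centered and free of $H$, so they do not affect expected suprema. Apply Chatterjee's inequality on a $\delta$-net of $T$ with at most $(C/\delta)^{km}$ points, and bound the oscillations by Lemma 9. The two expected suprema then differ by at most $o(\sqrt m)+C\delta^{1/5}\sqrt m$, and $\delta$ is arbitrary. ∎

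**Lemma 12.** *There are an absolute constant $C_1$ and nonrandom matrices $L=L_n$ with $|L|\le C_1$ such that*

$$\Gamma\le\Gamma(\langle L,s\rangle)+o(\sqrt m).$$

*In case (M) the rank of $L$ is at most $r$. In the other cases $L=0$.*

**Proof.** In cases (L) and (R), $\Gamma=\Gamma(0)$. In case (M), let $\mathcal N$ be a $\tau_n$-net, containing $0$, of the matrices of rank at most $r$ and norm at most $C_1$. By [5, Lemma 3.1] we can take

$$\log\#\mathcal N\le Cr(p+q)\log(CC_1/\tau_n)=o(m).$$

Write $U\in\mathbb S$ as $U_1+U_2$, where $U_1$ retains the $r$ largest singular values. Then $U_1\perp U_2$ and $|U_2|_{op}\le r^{-1/2}$.

If $|U_2|<1/C_1$, then $U$ is within $4/C_1$ of $L/|L|$ for some nonzero $L\in\mathcal N$. By Lemma 9, the expected supremum of $Y_U$ over these $U$ is at most $CC_1^{-1/5}\sqrt m+o(\sqrt m)$. By (A.8) and Sudakov's minoration, $\Gamma(0)\ge c\sqrt m$. We fix $C_1$ so large that this expected supremum is eventually at most $\Gamma(0)$.

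If $|U_2|\ge1/C_1$, put $H=U_2/|U_2|$ and choose $L\in\mathcal N$ within $\tau_n$ of $U_1/|U_2|$. For large $n$ we have $H\in\mathcal H(L)$, and $U$ is within $2\tau_n$ of $(L+H)/|L+H|$. By Lemma 9 this approximation costs $o(\sqrt m)$. For each $L$, Lemma 11 gives

$$E\sup_{H\in\mathcal H(L)}Y_{L+H}\le\Gamma(\langle L,s\rangle)+o(\sqrt m).$$

We now have $e^{o(m)}$ suprema of Gaussian processes with variances at most one. By concentration, the expectation of the largest exceeds the largest expectation by $o(\sqrt m)$. Choose $L\in\mathcal N$ to maximize $\Gamma(\langle L,s\rangle)$. ∎

The next lemma shows that a tilt of size $\eta$ costs only $o(\eta)\sqrt m$.

**Lemma 13.** *Let $A,D$ be independent and symmetric, with $EA^2\le C_1^2$ and $ED^2=1$. For each sufficiently small fixed $\eta>0$ and all large $m$, uniformly in $A$ and $D$,*

$$\Gamma(A+\eta D)\ge\Gamma(A)-C\eta^{5/4}\sqrt m.$$

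**Proof.** $Q(\theta,a)$ is the probability that $-a$ lies between two standard normal variables with correlation $\cos\theta$. So it is $C$-Lipschitz in $a$. Moreover,

$$|\partial_a^2Q(\theta,a)|\le C\theta/\cos(\theta/2).$$

For $\theta\le\pi/2$ this follows by differentiating the density of $N_1$ twice, since $E|N_2|\le\theta$. For $\theta>\pi/2$ it follows because $Q$ is the convolution of that density with the $C$-Lipschitz function $a\mapsto P(|N_2|>|a|)$.

Put $\gamma=\eta^{3/4}$. Since $ED=0$, we have $|b(A+\eta D)^2-b(A)^2|\le C\eta^2$. In (A.7), use the second derivative bound when $\cos(\theta/2)\ge\gamma$ and the Lipschitz bound otherwise. With (A.8) this gives

$$(1-C\eta^{5/4})\,d_A(\theta)\le d_{A+\eta D}(\theta)+C\eta\,I\big(\cos(\theta/2)<\gamma\big). \tag{A.9}$$

The last term concerns nearly antipodal pairs. To handle it, cover $\mathbb S$ by $N\le e^{C\gamma^2m}$ caps $\{H:\langle H,J\rangle\ge\gamma\}$ with $J\in\mathbb S$. This is possible for large $m$. A cap at level $2\gamma$ has measure at least $e^{-C\gamma^2m}$, so $2m\log(3/\gamma)e^{C\gamma^2m}$ random caps at that level cover a $\gamma$-net with positive probability.

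Assign each $H$ to a cap $i(H)$ that contains it. Two points assigned to the same cap satisfy $\cos(\theta/2)=|H+\bar H|/2\ge\gamma$. Let $\xi_1,\dots,\xi_N$ be independent standard normal variables, independent of $X_{A+\eta D}$. By (A.9), the increments of

$$X_{A+\eta D}(H)+\sqrt{C\eta}\ \xi_{i(H)}$$

dominate those of $(1-C\eta^{5/4})^{1/2}X_A(H)$. The Sudakov–Fernique inequality gives

$$(1-C\eta^{5/4})^{1/2}\,\Gamma(A)\le\Gamma(A+\eta D)+C\sqrt{\eta\log N}.$$

The lemma follows because $\sqrt\eta\,\gamma=\eta^{5/4}$ and $\Gamma(A)\le C\sqrt m$. ∎

The following lemma adapts Chatterjee's proof of disorder chaos and multiple valleys [8]. Its interpolation step is of the kind due to Latała [26, Section 1.4].

**Lemma 14.** *Fix $k$ and $\delta>0$. Let $W,W_1,\dots,W_k$ be independent centered Gaussian processes on $\mathbb S$, with the $W_j$ identically distributed. Suppose that:*

- *each covariance is a power series in $t=\langle H,\bar H\rangle$ with nonnegative coefficients of sum at most one;*
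- *the mean squared increments are at most $C|H-\bar H|$;*
- *the covariance $\xi(t)$ of $W$ has no constant or linear term.*

*Then, on an enlarged probability space, there are random points $H_1,\dots,H_k$, each uniform on $\mathbb S$, such that*

$$E(W+W_j)(H_j)\ge E\sup(W+W_1)-\delta\sqrt m,\qquad E\langle H_j,H_l\rangle^2\to0\quad(j\ne l).$$

*The convergence, as $m\to\infty$, is uniform over such processes.*

**Proof.** Let $\widetilde W_j$ be independent copies of $W$. For $0\le\rho\le1$ put

$$X_j^\rho=\sqrt\rho\,W+\sqrt{1-\rho}\,\widetilde W_j+W_j.$$

Each of these has the law of $W+W_1$. Given the processes, draw the $H_j$ independently, with densities proportional to $\exp(\beta\sqrt mX_j^\rho)$ with respect to the uniform probability $dH$, where $\beta\ge1$. By rotation invariance each $H_j$ is uniform.

Relative entropy is nonnegative, and a cap of radius $a\le1$ has measure at least $(a/3)^m$. Using Dudley's bound for the oscillation at distance $a$, we get

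$$EX_j^\rho(H_j)\ge\frac1{\beta\sqrt m}E\log\int e^{\beta\sqrt mX_j^\rho}dH\ge E\sup X_j^\rho-\Big(Ca^{1/5}+\frac{\log(3/a)}\beta\Big)\sqrt m.$$

Also $E\sup|W+W_j-X_j^\rho|\le C\sqrt{(1-\rho)m}$. The first claim follows by taking $a$ small, then $\beta$ large, then $\rho<1$ close to one, all depending only on $\delta$.

Put $\rho_0=1/(32\beta^2)$ and $\phi(\rho)=E\langle H_1,H_2\rangle^2$. It remains to show that

$$\phi(\rho)\le(4/m)^{\log\rho/\log\rho_0}\qquad(\rho_0\le\rho<1). \tag{A.10}$$

Each process is an almost surely uniformly convergent sum of independent homogeneous Gaussian polynomials. So it suffices to prove (A.10) for finite sums.

Let $\bar H_1,\bar H_2$ be a second, conditionally independent, draw from the same two densities. Only the cross-covariance $\rho\xi$ of $X_1^\rho$ and $X_2^\rho$ depends on $\rho$. Put $t=\langle H_1,H_2\rangle$. For fixed $\lambda\ge0$, Gaussian integration by parts gives

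$$\frac{\partial}{\partial\rho}Ee^{\lambda mt^2}=\beta^2m\,E\Big[e^{\lambda mt^2}\Big(\xi(t)-\xi(\langle H_1,\bar H_2\rangle)-\xi(\langle\bar H_1,H_2\rangle)+\xi(\langle\bar H_1,\bar H_2\rangle)\Big)\Big].$$

The four inner products have the same law, and $|\xi(t)|\le t^2$. Expanding the exponential and applying Hölder's inequality to each term bounds the right side by $4\beta^2m\,E(t^2e^{\lambda mt^2})$. It follows that

$$\rho\mapsto E\exp\big((\tfrac14-4\beta^2\rho)mt^2\big)$$

is nonincreasing on $[0,\rho_0]$. At $\rho=0$ the points $H_1,H_2$ are independent and uniform, so its value is at most $\sqrt2$. At $\rho_0$ we obtain $1+m\phi(\rho_0)/8\le\sqrt2$, and hence $\phi(\rho_0)\le4/m$.

The conditional expectation of $H_j\otimes H_j$ given $\sqrt\rho\,W+\sqrt{1-\rho}\,\widetilde W_j$ is a fixed function of this process, of norm at most one. The number $\phi(\rho)$ is the expected inner product of the values of that function at two $\rho$-correlated Gaussian vectors. By the Hermite expansion, $\phi(\rho)=\sum_lc_l\rho^l$ with $c_l\ge0$ and $\sum_lc_l\le1$. Jensen's inequality gives $\phi(\rho_0^\gamma)\le\phi(\rho_0)^\gamma$ for $0<\gamma\le1$, which proves (A.10). ∎

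We now combine the last four lemmas.

**Lemma 15.** *Fix a sufficiently small $\eta>0$, and let $k=\lceil\eta^{-4}\rceil$. For all large $n$ and every $w\in\mathbb S$ there are a number $b\ge c$ and a nonrandom set $T_w\subset\mathbb S^k$ such that*

$$\Big\|\frac1k\sum_j\sigma_{U_j}-b\eta\langle w,s\rangle\Big\|_2\le C\eta^2\quad\text{for all }(U_1,\dots,U_k)\in T_w, \tag{A.11}$$

$$E\max_{T_w}\frac1k\sum_jY_{U_j}\ge\Gamma-C\eta^{5/4}\sqrt m. \tag{A.12}$$

*Moreover $\#T_w\le e^{Km}$, where $K$ depends only on $\eta$.*

**Proof.** Let $L$ be as in Lemma 12, and put $A=\langle L,s\rangle$ and $b=b(A)$. By Jensen's inequality $b\ge2\varphi(C_1)$.

We first find $L_1,\dots,L_k$ such that each $A_j=\langle L_j,s\rangle$ has the law of $A$, and $A_1,\dots,A_k$ and $D=\langle w,s\rangle$ are independent. In cases (L) and (R) take $L_j=0$.

In case (M), rotate $e$ and the random coordinates of $x$ so that $\langle L,s\rangle$ involves only $r$ coordinates of each. This does not change its law. There are at least $r-1$ disjoint blocks, each consisting of $r$ columns and $r$ rows other than the intercept row. On the rows and columns of some $k$ of these blocks, $w$ has squared norm at most $2k/(r-1)$. Set those entries of $w$ to zero and renormalize. This changes $w$ by $o(1)$, which does not affect (A.11). Now place a copy $L_j$ of the rotated $L$ in each of the $k$ blocks, together with its entries in the intercept row if there is one. The required independence follows.

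Put $V_j=L_j+\eta w$. Let $T$ be the set of $k$-tuples from $\mathcal H(V_1,\dots,V_k,w)$ with $|\langle H_j,H_l\rangle|\le\eta^4$ for $j\ne l$. We prove (A.11) and (A.12) for the directions $U_j=V_j+H_j$. Write

$$\bar\alpha_l(D)=E[\alpha_l(A_1+\eta D)\mid D],\qquad a_l=E\,\bar\alpha_l(D)^2,$$

so that $\sum_la_l\le1$.

The variables $\operatorname{sgn}(A_j+\eta D+\langle H_j,G\rangle)-\bar\alpha_0(D)$ are centered and have variance at most one. Two of them have covariance $\sum_{l\ge1}a_lt^l$ with $|t|\le\eta^4$. Their average therefore has $L^2$ norm at most $\sqrt2\eta^2$. Since $A$ is symmetric, Taylor's formula gives $|\bar\alpha_0(D)-b\eta D|\le C\eta^2D^2$. Together with (A.2) and Lemma 11(a), this proves (A.11).

Next, comparing covariances shows that the processes of Lemma 11(b) can be represented as

$$X_j(H)=\sqrt{a_0}\,\xi_0+\big(\operatorname{Var}\bar\alpha_1(D)\big)^{1/2}\langle H,G\rangle+W(H)+W_j(H).$$

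Here $\xi_0$ is standard normal, $W$ has covariance $\sum_{l\ge2}a_lt^l$, each $W_j$ has covariance $\sum_{l\ge0}\big(E\alpha_l(A_1+\eta D)^2-a_l\big)t^l$, and all these components are independent.

The function $a\mapsto E\alpha_1(A+a)$ is even and has a bounded second derivative. Thus $\operatorname{Var}\bar\alpha_1(D)\le C\eta^4$, and the first two terms change expected suprema by at most $C\eta^2\sqrt m$.

Apply Lemma 14 with $\delta=\eta^2$. The resulting tuple lies in $T$ with probability tending to one. The complementary event contributes $o(\sqrt m)$ to the expectation, because $E\sup|W+W_j|^2\le Cm$. Therefore

$$E\sup_T\frac1k\sum_jX_j(H_j)\ge\Gamma(A_1+\eta D)-C\eta^2\sqrt m.$$

Lemmas 11(b), 13 and 12 now give (A.12).

Finally, replace each $U_j/|U_j|$ by a nearest point of an $\eta^{10}$-net of $\mathbb S$. By Lemma 9 this changes only the constants in (A.11) and (A.12). It leaves at most $(3\eta^{-10})^{km}$ tuples. ∎

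**Proof of Theorem 3.** Fix a small $\eta>0$. We claim that, with probability tending to one,

$$F_n(h)\ge F_n(0)+c\eta|h|-C\eta^{5/4}\sqrt m\qquad\text{for all }h\in\mathbb R^{p\times q}. \tag{A.13}$$

For a tuple in $T_w$ put $\bar f=k^{-1}\sum_jf_{U_j}$ and $\bar g=k^{-1}\sum_jg(U_j)$. Let $v=C\eta^2$ be the right side of (A.11). Projecting (A.11) on the linear functions of $s$ and on their orthogonal complement gives

$$|\bar g-b\eta w|\le v,\qquad\|\bar f\|_2\le v.$$

By Lemma 10 with $a=2v$ and by (A.12), the inequality

$$\max_{T_w}\mathbb G_n\bar f\ge\Gamma-C\eta^{5/4}\sqrt m$$

fails with probability at most $e^{-2m+o(m)}$. A $1/2$-net of $\mathbb S$ can be chosen with at most $5^m$ points, and $5<e^2$. So with probability tending to one the inequality holds for all $w$ in this net.

Given $h$, choose $w$ in the net with $\langle w,h\rangle\ge|h|/2$. A supremum is at least an average, so

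$$F_n(h)\ge\max_{T_w}\{\mathbb G_n\bar f+\langle\bar g,h\rangle\}\ge\Gamma-C\eta^{5/4}\sqrt m+(b\eta/2-v)|h|.$$

On the other hand, $F_n(0)\le\Gamma+o_P(\sqrt m)$, by Lemma 10 on an arbitrarily fine net of $\mathbb S$ together with Lemma 9. This proves (A.13).

We have $E|S_n|^2=m$ and $\operatorname{Var}|S_n|^2\le2m+Cm^2/n$. Hence $|S_n|^2/m\to1$ in probability. With Theorem 1, this shows that $\widetilde B_n$ and all the $\widehat B(Z^*)$ lie in the range of Lemma 8 with probability tending to one.

Put $\widehat h=\kappa\sqrt n\,(\widetilde B_n-\widehat B(Z^*))$. By (A.5) and Lemma 8, uniformly on $\mathcal Z_{\nu_n}$,

$$F_n(\widehat h)\le F_n(0)+4\nu_n/\sqrt n+o_P(\sqrt m)=F_n(0)+o_P(\sqrt m). \tag{A.14}$$

Then (A.13) gives $|\widehat h|\le C\eta^{1/4}\sqrt m$ with probability tending to one. Since $\eta$ is arbitrary, the first assertion follows. The second follows from the first and from $|S_n|^2/m\to1$. ∎

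**Proof of Corollary 4.** Since $p/n\to0$, the matrix $n^{-1}\sum_ix_ix_i'$ converges to $I$ in spectral norm. Given the $\zeta_i$, the variable $|\sum_i\zeta_ix_ie_i'|^2$ has mean $m\sum_i\zeta_i^2$ and variance at most

$$Cm^2\sum_i\zeta_i^4+2m\Big(\sum_i\zeta_i^2\Big)^2.$$

Because $E\zeta^2<\infty$, we have $\sum_i\zeta_i^4=o_P(n^2)$. It follows that

$$\widehat B_{LS}=\frac1n\sum_i\zeta_ix_ie_i'+o_P\big(\sqrt{m/n}\big),\qquad\frac nm|\widehat B_{LS}|^2\xrightarrow{P}E\zeta^2. \tag{A.15}$$

Theorem 3 now gives the limit, and $(E\zeta^{-1})^2E\zeta^2\ge1$ by Jensen's inequality. For $\zeta=1$ in cases (L) and (M), the leading term of (A.15) is $\widetilde B_n$. ∎

**Proof of Proposition 5.** Take $B_1$ with $|B_1|=\gamma\sqrt{m/n}$. The total variation distance between single observations with coefficients $0$ and $B_1$ is at most $E|B_1'x|/\sqrt{2\pi}\le|B_1|/2$. We can therefore couple samples $Z$ and $\bar Z$ from the two models so that, with probability tending to one, they differ in at most $\nu_n$ observations. Then $Z$ is an admissible contamination of both.

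Taking the inner product of (A.15) with $B_1/|B_1|$ in each model gives

$$|\widehat B_{LS}(\bar Z)-\widehat B_{LS}(Z)|\ge(1-o_P(1))|B_1|.$$

So, with probability tending to one, $T_n(Z)$ is at distance at least $|B_1|/3$ from one of these two matrices. One of the two alternatives has probability at least $1/2-o(1)$. ∎

**Proof of Theorem 6.** In standardized coordinates the statistic is $\kappa\sqrt n\langle J,\widehat B\rangle$ with $J\in\mathbb S$. In case (M) with intercept, the first row of $J$ is zero. The statistic equals $\langle J,S_n\rangle-\langle J,\widehat h\rangle$. The first term tends to $N(0,1)$ by (A.2) and Lyapunov's theorem.

By equivariance, $\widehat h$ has the same law as $O_1\widehat hO_2$, where $O_1$ and $O_2$ are independent Haar orthogonal transformations of the random coordinates of $x$ and of $\mathbb R^q$. Moreover,

$$E\big[\langle J,O_1\widehat hO_2\rangle^2\mid\widehat h\big]\le2|\widehat h|^2/m.$$

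The right side tends to zero in probability by Theorem 3. Hence $\langle J,\widehat h\rangle=o_P(1)$. ∎

**Proof of Theorem 7.** In cases (L) and (R) we identify matrices with vectors, and $g(U)=\sqrt{2/\pi}\,U$ on $\mathbb S$. Let $t^*(U,B)$ be the median, in the sample $Z^*$, of $\langle U,y_i-B\rangle$ in case (L) and of $(y_i-B'x_i)/U'x_i$ in case (R). It is odd in $U$, so the criterion is $\sup_{U\in\mathbb S}a^*(U)t^*(U,B)$, where $a^*(U)$ is the scale factor. By the uniform convergence over slabs used in Proposition 2, $a^*(U)$ converges uniformly to a constant $a>0$.

For an original observation, the sign of the $i$th term minus $t$ is $\psi_{U,B+tU}(z_i)$. The replaced and omitted terms number at most $\nu_n+p=o(\sqrt{nm})$. The approximation that Lemma 8 gives for $\sqrt nP_n\psi_{U,B+tU}$ is linear in $t$, with slope $-\kappa\sqrt{2n/\pi}$. Evaluate it at distance $\delta\sqrt{m/n}$ on each side of its zero, with $\delta>0$ arbitrary. This yields

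$$\kappa\sqrt{2n/\pi}\ t^*(U,B)=\mathbb G_nf_U+\langle g(U),S_n-\kappa\sqrt nB\rangle+o_P(\sqrt m),$$

uniformly in $U$, in $Z^*$ and in $|B|\le K\sqrt{m/n}$.

In particular $\sup_U|t^*(U,0)|=O_P(\sqrt{m/n})$. For $U=-B/|B|$ we have $t^*(U,B)=t^*(U,0)+|B|$. Hence every minimizer has norm $O_P(\sqrt{m/n})$.

On this range, $\sqrt n$ times the criterion is a fixed positive multiple of $F_n(S_n-\kappa\sqrt nB)$, up to $o_P(\sqrt m)$. Thus every minimizer satisfies $F_n(\widehat h)\le F_n(0)+o_P(\sqrt m)$, as in (A.14). The proofs of Theorem 3, Corollary 4 and Theorem 6 now apply unchanged. ∎
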